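\documentclass{amsart}
\usepackage{amssymb,mathptmx}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Slo}{\mathcal{S}}
\newcommand{\Zfree}{Z^{\mathrm{free}}}
\newcommand{\Zfix}{Z^{\mathrm{fix}}}
\newcommand{\Zper}{Z^{\mathrm{per}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The thermodynamic limit of random tilings]{The thermodynamic limit of random tilings\\ in arbitrary dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $k$ vectors in general position in $\R^d$, we consider tilings by the parallelotopes that they span, weighted by an arbitrary finite range potential. We prove that, at every phason strain for which all tile shapes have positive density, the pressure exists and is the same for periodic approximants, for fixed cut-and-project boundary conditions, and for free boundary conditions. It is a continuous and quasiconcave function of the strain, and its integral gives the weight of the tilings that follow a smooth macroscopic profile. This establishes, in particular, the existence of the entropy function of the icosahedral random tiling model. The proof glues tilings together after deleting a small fraction of their de Bruijn surfaces, and requires neither monotonicity nor an extension theorem for height functions.
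\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The configurational entropy is the basic quantity in the random tiling theory of quasicrystals \cite{Elser,Henley}. In the standard models one fixes $k$ vectors in $\R^d$ and tiles space with the parallelotopes spanned by $d$ of them. These are the \emph{$k \to d$ tilings}, and $k-d$ is their \emph{codimension}. Lozenge tilings are of type $3 \to 2$, tilings by Penrose rhombi are of type $5 \to 2$, and the rhombohedron tilings that model icosahedral alloys are of type $6 \to 3$.

Each such tiling is the projection of a $d$-dimensional surface made of faces of the lattice $\Z^k$. The average \emph{slope} $E$ of this surface is, up to an additive constant, the \emph{phason strain}, and it determines the density of every tile shape. The theory presupposes an entropy per unit volume $p(E)$ that does not depend on how the slope is imposed, and assigns to a macroscopic profile $g$ on a region $\Omega$ the entropy
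\begin{equation}
\label{functional}
\int_\Omega p(Dg(u))\,du .
\end{equation}
Numerical values, such as the estimates of the phason elastic constants and of the entropy of the icosahedral model \cite{SEH,Strandburg}, are extrapolated from finite systems, usually \emph{periodic approximants}. The same is done in the presence of an interaction between tiles \cite{DS}, where \emph{pressure} takes the place of entropy.

Independence from boundary conditions is a real issue here, since a fixed boundary can lower the entropy per tile \cite{Destainville}. Destainville, Widom, Mosseri, and Bailly record the general belief that free and periodic tilings of matching composition have the same limiting entropy \cite{DWMB,WDMB}, and Richard, H\"offe, Hermisson, and Baake point out that this has to be shown for each model \cite[Section 2]{RHHB}. Fixed boundaries that are macroscopically flat are expected to give that same value \cite{WMDB}.

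In codimension one the surface is described by a scalar height function, and there is a complete theory, due to Cohn, Kenyon, and Propp \cite{CKP}, Sheffield \cite{Sheffield}, Lammers \cite{Lammers}, and Lammers and Tassy \cite{LT}. There, two tilings are glued by taking maxima and minima of height functions. In higher codimension the height is a vector and this operation is not available. In dimension three there is the further difficulty that tiles can form jammed cycles \cite{DD}. To our knowledge, the existence of the limit along approximants has remained open for the icosahedral model, even without interaction.

In this paper we treat all $k > d \geq 2$, all vectors in general position, and all finite range potentials. We call a slope \emph{nondegenerate} if it gives positive density to every tile shape; this is an open condition, satisfied at zero phason strain. For every nondegenerate $E$ we prove that
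\begin{equation}
\lim \frac{\log \Zper}{\text{volume}} = \lim \frac{\log \Zfix}{\text{volume}} = \lim \frac{\log \Zfree}{\text{volume}} = p(E).
\end{equation}
The three partition functions count, respectively, periodic tilings whose slopes tend to $E$, tilings with a cut-and-project boundary of slope $E$, and patches with free boundary that stay macroscopically close to the plane of slope $E$. We also justify Eq.~(\ref{functional}) for $C^1$ profiles, and show that $p$ is continuous and quasiconcave. Without nondegeneracy the statement is false.

The main step is a gluing procedure. A tiling contains $k$ families of \emph{de Bruijn surfaces}, and its tiles are the points where $d$ surfaces cross. Deleting surfaces is a classical operation that yields another tiling. We keep only those surfaces whose rescaled index is close to a Cantor set of almost full measure, which costs little entropy. For a nondegenerate slope, the places where $d$ families still meet then concentrate near a totally disconnected set. Hence the bulk of a patch can be surrounded by a layer that contains no tiles at all, and along this layer the patch can be attached to a standard tiling.

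Section~\ref{sec2} introduces tilings, grids, and the three partition functions. Section~\ref{sec3} contains the gluing argument. In Section~\ref{sec4} we derive from it the main result, Theorem~\ref{main}. Section~\ref{sec5} discusses earlier results, some consequences, and the degenerate case.

\section{Preliminaries: tilings, grids, and partition functions}
\label{sec2}

We use the maximum norm on $\R^d$ and $\R^k$, and the corresponding operator norm. Lebesgue measure is denoted by $|\cdot|$, and all cubes are parallel to the axes. For an open set $\Omega \subseteq \R^d$ we put $\partial_t\Omega := \{u \in \Omega : \dist(u,\R^d \setminus \Omega) \leq t\}$. A function $\R \to \R$ acts on $\R^k$ coordinatewise.

\subsection{Tilings and cycles}

Fix $k > d \geq 2$ and a linear map $P: \R^k \to \R^d$ such that any $d$ of the vectors $v_i := Pe_i$ are linearly independent. Throughout, $I$ is a $d$-element subset of $\{1,\dots,k\}$, and $\chi(I)$ is the sign of $\det(v_i)_{i \in I}$. For a $k \times d$ matrix $A$, let $A_i$ be its $i$th row and $A_I$ the submatrix with rows in $I$. We say that $A$ is {\bf positive} if $\chi(I)\det A_I > 0$ for all $I$, and {\bf nonnegative} if the weak inequalities hold.

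A {\bf slope} is a linear map $E: \R^d \to \R^k$ with $PE = \id$. It is {\bf nondegenerate} if it is positive. The nondegenerate slopes form a relatively open set $\Slo$, which contains the slope $P^{T}(PP^{T})^{-1}$ of zero phason strain.

A {\bf cell} of type $I$ is a set $Q = z + \sum_{i \in I}[0,1]e_i$ with $z \in \Z^k$. Its {\bf tile} is $PQ$, and $Q^\circ$ is its relative interior. The union $\Sigma$ of all cells consists of the points with at least $k-d$ integer coordinates. A point with more than $k-d$ integer coordinates lies in no $Q^\circ$.

Let $x$ be a set of cells such that $P$ is injective on $\bigcup x$. The inverse map $h_x$ is the {\bf height function} of $x$. We call $x$ a {\bf tiling} if its tiles cover $\R^d$, and a {\bf patch over} a compact set $D$ if its tiles cover $D$ and all meet $D$. A patch is not required to extend to a tiling. These are the usual lifts of face-to-face tilings; see \cite{Henley}. The function $h_x$ is affine on each tile with nonnegative derivative, and it is Lipschitz on convex sets with a constant depending only on $P$. Tiles of $x$ have disjoint interiors, so the number of them contained in a set is at most a constant times its volume.

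Orient every cell so that $P$ preserves its orientation. A formal sum $\sum n_Q Q$, possibly infinite, is a {\bf cycle} if its cellular boundary vanishes. We identify a set of cells with their sum. The next criterion is of a standard kind.

\begin{lemma}
\label{cycle}
A formal sum $x = \sum n_Q Q$ with nonnegative integer coefficients is a tiling if and only if it is a cycle and $\sum n_Q 1_{PQ} = 1$ a.e.
\end{lemma}

\begin{proof}
Two cells with a common facet $S$ induce opposite orientations on it exactly when their tiles lie on opposite sides of $PS$. Let $x$ be a tiling, $S$ a facet of one of its cells, and $u$ a relative interior point of $PS$. Every cell of $x$ whose tile contains $u$ contains $h_x(u)$, and hence $S$. There is exactly one such cell on each side of $PS$, so $x$ is a cycle.

Conversely, under the two conditions we have $n_Q \leq 1$, the tiles form a locally finite cover of $\R^d$ with disjoint interiors, and each facet of a cell of $x$ is shared with a cell of $x$ on the opposite side. Suppose that $u \in PQ \cap PQ'$ with $Q,Q' \in x$. Take a ball around $u$ meeting only those faces of tiles that contain $u$. Inside it, join an interior point of $PQ$ to one of $PQ'$ by a generic segment. Each time the segment leaves a tile through a facet $PS$, it enters the tile of the other cell containing $S$. Since $u \in PS$, these two cells have the same point above $u$. The same is therefore true of $Q$ and $Q'$, and $P$ is injective on $\bigcup x$.
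\end{proof}

A finite cycle projects to a compactly supported $d$-cycle in $\R^d$, so it satisfies $\sum n_Q1_{PQ} = 0$ a.e. This gives the following.

\begin{corollary}
\label{surgery}
Let $x$ be a tiling, and let $w_j$ be finite integral cycles whose tiles lie in pairwise disjoint open sets. If $x + \sum_j w_j \geq 0$, then this sum is a tiling.
\end{corollary}

We will produce cycles from maps. For a closed cube $D \subseteq \R^d$ and a Lipschitz map $F: D \to \Sigma$, define
\begin{equation}
[F] := \sum_Q n_Q Q, \qquad n_Q := \int_{F^{-1}(Q^\circ)} \chi(I)\det (DF)_I\,du \quad \text{for $Q$ of type $I$}.
\end{equation}
If $Q$ does not meet $F(\partial D)$, then $n_Q$ is the degree of $F$ over $Q$. Thus $[F]$ represents the image of the fundamental class of $(D,\partial D)$ in cellular homology, relative to the cells that meet $F(\partial D)$. Two maps that agree on $\partial D$ define together a map from the $d$-sphere to $\Sigma$. Consequently,
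\begin{equation}
\label{sphere}
F = F' \text{ on } \partial D \implies [F] - [F'] \text{ is a finite integral cycle.}
\end{equation}

\subsection{Grids and their dual tilings}

A {\bf grid} is a $C^1$ map $G: \R^d \to \R^k$ such that $DG$ is positive everywhere and $PG - \id$ is bounded. It is {\bf generic} if no value $G(u)$ has more than $d$ integer coordinates. In that case, a {\bf crossing} is a point $u$ such that $I = \{i : G_i(u) \in \Z\}$ has exactly $d$ elements. We associate with it the cell
\begin{equation}
Q_u := z + \sum_{i \in I}[0,1]e_i, \qquad z_i := \lceil G_i(u) \rceil - 1 \quad (1 \leq i \leq k).
\end{equation}
By the inverse function theorem, a bounded set contains finitely many crossings. Every point of $Q_u$ is within distance $1$ of $G(u)$. The {\bf dual} of $G$ is $x(G) := \sum_u Q_u$. This is the multigrid construction of de Bruijn \cite{deBruijn}, in the generalized form of \cite{SSL}. We include a proof that it gives a tiling.

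For $0 < s < 1/2$, let $R_s: \R \to \R$ be the continuous function that equals $a$ on $[a+s,a+1-s]$ for each $a \in \Z$ and is affine in between. Fix a closed cube $D$. By genericity and compactness, $R_s \circ G$ maps $D$ into $\Sigma$ when $s$ is small, and its derivative is nonnegative a.e. The preimages of the sets $Q^\circ$ lie in small neighborhoods of the crossings, on each of which the relevant $d$ coordinates of $G$ form a diffeomorphism. Hence, for small $s$,
\begin{equation}
\label{round}
[R_s \circ G|_D] = \sum_{u \in D \text{ crossing}} \lambda_u Q_u, \qquad 0 \leq \lambda_u \leq 1, \qquad \lambda_u = 1 \text{ if } u \in \inte D.
\end{equation}

\begin{lemma}
\label{dual}
The dual of a generic grid is a tiling.
\end{lemma}

\begin{proof}
Let $F = R_s \circ G|_D$ be as above. Then $PF - \id$ is bounded independently of $D$ and $s$. Given a compact set $A$, take $D$ to be a large cube centered at the origin. No cell whose tile meets $A$ can then meet $F(\partial D)$, and each such cell has the same coefficient in $x(G)$ and in $[F]$. So the boundary of $x(G)$ vanishes above $A$, and the tiles of $x(G)$ cover a.e.\ $v \in A$ with multiplicity $\deg(PF,D,v) = 1$. Now apply Lemma~\ref{cycle}.
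\end{proof}

If $E \in \Slo$, $\theta \in [0,1]^k$, and the grid $E + \theta$ is generic, then $x(E+\theta)$ is a {\bf cut-and-project tiling} of slope $E$. It has $|\det E_I|$ tiles of type $I$ per unit volume.

\begin{lemma}
\label{generic}
Let $G$ be a grid. Then $G + \theta$ is generic for a.e.\ $\theta \in \R^k$. If $\zeta \geq 0$ is smooth with compact support, and $G(u)$ has at most $d$ integer coordinates whenever $\zeta(u) = 0$, then $G + \zeta\theta$ is a generic grid for a.e.\ small $\theta$.
\end{lemma}

\begin{proof}
If $G + \zeta\theta$ is not generic, then for some set $J$ of $d+1$ indices and some $n \in \Z^J$, the vector $\theta_J$ is a value of the $C^1$ map $(n - G_J)/\zeta$ from $\{\zeta > 0\} \subseteq \R^d$ to $\R^{d+1}$. These values form a null set. The first claim follows in the same way with $\zeta = 1$.
\end{proof}

Put $\kappa := 1 + \|P\|$, and call a grid {\bf tight} if $|PG(u) - u| < \kappa$ for all $u$. The grids $E + \theta$ above are tight, and the inequality is preserved by pointwise convex combinations and by small compactly supported perturbations. For a tight grid, $PQ_u$ lies within $2\kappa$ of $u$. So if two tight generic grids agree on the $2\kappa$-neighborhood of a set $A$, their duals have the same cells with tiles meeting $A$.

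\subsection{Partition functions}

A {\bf potential} of range $r$ assigns a real number $\varphi(Q,x)$ to each set of cells $x$ and each $Q \in x$. It is required to be invariant under translations by $\Z^k$, and to depend only on $Q$ and on the cells of $x$ within distance $r$ of $Q$. It is therefore bounded. For finite $x$ we write $\varphi(x) := \sum_{Q \in x}\varphi(Q,x)$. Adding or removing one cell changes $\varphi(x)$ by a bounded amount. We fix a potential from now on; the case $\varphi = 0$ is that of entropy.

The letter $C$ denotes constants that may depend on $P$ and $\varphi$, and on the slope, profile, or macroscopic region under consideration, but never on scales or small parameters.

For a compact set $D$, a map $g: D \to \R^k$, and $\rho > 0$, the {\bf free partition function} is
\begin{equation}
\Zfree(D,g,\rho) := \sum_\omega e^{\varphi(\omega)},
\end{equation}
where $\omega$ ranges over the patches over $D$ with $|h_\omega - g| \leq \rho$ on $D$.

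For a tiling $x$ and a bounded open set $\Omega$, let $x_\Omega := \{Q \in x : PQ \subseteq \Omega\}$. Given a generic grid $G$, let $X(\Omega,G)$ be the finite set of tilings $x$ with $x \setminus x_\Omega = x(G) \setminus x(G)_\Omega$. The {\bf fixed boundary partition function} is
\begin{equation}
\Zfix(\Omega,G) := \sum_{x \in X(\Omega,G)} e^{\varphi(x_\Omega)}.
\end{equation}

A {\bf period lattice} is a subgroup $\Lambda \leq \Z^k$ of rank $d$ on whose linear span $P$ is injective. Its slope is the one whose range is this span. The {\bf periodic partition function} is
\begin{equation}
\Zper(\Lambda) := \sum_x \exp \sum_{Q \in x/\Lambda}\varphi(Q,x),
\end{equation}
where $x$ ranges over the $\Lambda$-invariant tilings that have $0 \in \Z^k$ as a vertex.

Finally, the {\bf pressure} of a slope $E$ is defined as
\begin{equation}
p(E) := \lim_{\delta \downarrow 0}\ \limsup_{L \to \infty}\ L^{-d}\log\Zfree([0,L]^d,E,\delta L).
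\end{equation}
It is upper semicontinuous, because $|E - E'| \leq \|E-E'\|L$ on $[0,L]^d$.

We need two counting facts. First, let $\Omega_1,\dots,\Omega_J$ be disjoint open subsets of $\Omega$, and let $x_j \in X(\Omega_j,G)$. By Corollary~\ref{surgery}, $x(G) + \sum_j (x_j - x(G))$ belongs to $X(\Omega,G)$. Put $r' := (r+2)\kappa$. If $PQ$ meets $\Omega_j \setminus \partial_{r'}\Omega_j$, then all cells within distance $r$ of $Q$ have their tiles in $\Omega_j$. Bounding the number of the remaining cells by volume, we get
\begin{equation}
\label{super}
\log\Zfix(\Omega,G) \geq \sum_j \log\Zfix(\Omega_j,G) - C\Big|\Omega \setminus \bigcup_j \Omega_j\Big| - C\sum_j|\partial_{r'}\Omega_j|.
\end{equation}

The second fact is the usual lattice animal bound. Call two cells adjacent if they intersect, and let $\Delta$ be the number of cells adjacent to a given one. A patch over a connected set is connected for this relation.

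\begin{lemma}
\label{animal}
Let $0 < m \leq N$. The number of connected sets of at most $N$ cells that consist of a given nonempty set and at most $m$ further cells is at most $(e\Delta N/m)^m$.
\end{lemma}

\begin{proof}
Start from the given set. Repeatedly take the first untested cell, in a fixed enumeration, that is adjacent to the cells found so far, and ask whether it is present. The answers determine the set. There are at most $\Delta N$ of them, and at most $m$ are affirmative.
\end{proof}

In particular $p \leq C$. Cut-and-project tilings show that $p \geq -C$ on $\Slo$.

\section{Gluing by deletion of de Bruijn surfaces}
\label{sec3}

In this section we show that a nearly planar patch can be given a cut-and-project boundary at a small cost. Fix $E \in \Slo$, and write $D_t := [-t,1+t]^d$ for $t > -1/2$ and $D := D_0$.

\subsection{A separating layer}

\begin{lemma}
\label{layer}
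Let $0 < \eps < 1/2$ and $\eta > 0$. There exist a finite union $B \subseteq \R$ of compact intervals with $|B| < \eta$, a number $\tau > 0$, and a smooth function $\psi: D \to [0,1]$ with $\psi = 1$ on $D_{-\eps}$ and $\psi = 0$ on $\partial D$, such that the following holds. For every $u$ in the closure $Y$ of $\{0 < \psi < 1\}$, at least $k-d+1$ indices $i$ satisfy
\begin{equation}
[E_iu - \tau, E_iu + \tau] \subseteq B.
\end{equation}
\end{lemma}

\begin{proof}
Let $U \subseteq \R$ be open and dense with $|U| < \eta$. For each $I$, the set
\begin{equation}
W_I := \{u \in D : E_iu \notin U \text{ for all } i \in I\}
\end{equation}
is compact. It is totally disconnected, since the invertible map $E_I$ embeds it in $(\R \setminus U)^d$. By the sum theorem for dimension zero \cite[Chapter II]{HW}, the compact set $W := \bigcup_I W_I$ has a basis of relatively clopen sets. So it splits into disjoint compact sets $W^1 \supseteq W \cap D_{-\eps}$ and $W^0 \supseteq W \cap \partial D$.

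The compact sets $W^1 \cup D_{-\eps}$ and $W^0 \cup \partial D$ are disjoint. Choose $\psi$ equal to $1$ near the first and to $0$ near the second. Then $Y \cap W = \emptyset$, so for each $u \in Y$ there is $\tau_u > 0$ such that at least $k-d+1$ of the intervals $[E_iu - 2\tau_u, E_iu + 2\tau_u]$ lie in $U$. Cover $Y$ by finitely many of the sets $\{u' : |Eu' - Eu| < \tau_u\}$. Let $B$ be the union of the corresponding intervals contained in $U$, and $\tau$ the least of the corresponding $\tau_u$.
\end{proof}

\subsection{The gluing inequality}

\begin{proposition}
\label{glue}
Let $G = E + \theta$ be generic, with $\theta \in [0,1]^k$. For every sufficiently small $\eps > 0$ there is $\delta > 0$ such that, for all large $L$,
\begin{equation}
\log\Zfix(\inte LD_{2\eps},G) \geq \log\Zfree(LD,E,\delta L) - C\eps\log(1/\eps)L^d.
\end{equation}
\end{proposition}

\begin{proof}
Take $\eta \in (0,\eps)$ with $\eta/\eps$ sufficiently small in terms of $P$ and $E$. Let $B$, $\tau$, $\psi$, and $Y$ be given by Lemma~\ref{layer}. Choose $\delta \leq \min\{\tau,\eta\}$ such that the $2\delta$-neighborhood of $B$ has measure less than $2\eta$. Let $L$ be large, and put $\Omega := \inte LD_{2\eps}$.

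\smallskip
\emph{Step 1: the deletion map.} Let $B_L$ be the union of the intervals $[a,a+1]$, $a \in \Z$, that meet $LB$. Then $|B_L| \leq 2\eta L$. Define
\begin{equation}
c(t) := \int_0^t 1_{\R \setminus B_L}.
\end{equation}
The function $c$ is nondecreasing, maps $\Z$ to $\Z$, and satisfies $|c(t) - t| \leq 2\eta L$. It is an integer constant on each component of $B_L$ and an integer translation on each component of $\R \setminus B_L$. Moreover,
\begin{equation}
\label{inj}
c(t') = c(t) \text{ and } t \notin B_L \implies t' = t.
\end{equation}
Acting coordinatewise, $c$ maps $\Sigma$ to $\Sigma$. It deletes the de Bruijn surfaces indexed by $B_L$.

\smallskip
\emph{Step 2: a grid with the same gaps.} By mollifying $c$ and adding $\frac12 + \frac18\tanh t$, we obtain a smooth diffeomorphism $b$ of $\R$ with $b' > 0$ and $|b - c - \frac12| \leq \frac14$. In particular $|b^{-1}(t) - t| \leq 3\eta L$. Let $\zeta: \R^d \to [0,1]$ be smooth, equal to $1$ on $LD$, supported in $LD_\eps$, and with $|\nabla\zeta| \leq C/(\eps L)$. Define $H_i(u)$ as the unique solution $t$ of
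\begin{equation}
(1 - \zeta(u))\,t + \zeta(u)\,b^{-1}(t) = G_i(u).
\end{equation}
Then $H$ is smooth, $H = b \circ G$ on $LD$, $H = G$ where $\zeta = 0$, and $|H - G| \leq 3\eta L$. Differentiating gives
\begin{equation}
\big(1 - \zeta + \zeta\,(b^{-1})'(H_i)\big)\nabla H_i = E_i - \big(b^{-1}(H_i) - H_i\big)\nabla\zeta.
\end{equation}
So $DH$ is obtained from a matrix within $C\eta/\eps$ of $E$ by multiplying its rows by positive numbers, and $H$ is a grid.

Using Lemma~\ref{generic}, replace $H$ by a generic grid $H + \zeta\theta'$ with $|\theta'| < 1/8$, still denoted by $H$. Put $F_0 := R_s \circ H|_{LD}$, where $s < 1/8$ is small enough for Eq.~(\ref{round}). Then $x(H) - [F_0]$ is nonnegative and involves only crossings outside $\inte LD$. On $LD$ we have $|H_i - c(G_i) - \frac12| < \frac38$, and hence
\begin{equation}
\label{agree}
u \in LD \text{ and } G_i(u) \in B_L \implies F_0(u)_i = c(G_i(u)) \in \Z.
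\end{equation}

\smallskip
\emph{Step 3: inserting a patch.} Let $\omega$ be a patch over $LD$ with $|h_\omega - E| \leq \delta L$ on $LD$. For $u \in LD$, define
\begin{equation}
F_\omega(u) := \psi(u/L)\,c(h_\omega(u)) + (1 - \psi(u/L))\,F_0(u).
\end{equation}
If $u \in LY$, then for at least $k-d+1$ indices $i$ the interval $[E_iu - \tau L, E_iu + \tau L]$ lies in $B_L$. It contains both $h_\omega(u)_i$ and $G_i(u)$. By Eq.~(\ref{agree}), $c(h_\omega(u)_i)$ and $F_0(u)_i$ are the same integer for these $i$. Thus $F_\omega(u)$ belongs to $\Sigma$ but to no $Q^\circ$.

Near any other point of $LD$, the map $F_\omega$ coincides with $c \circ h_\omega$ or with $F_0$. Both take values in $\Sigma$ and have nonnegative derivative a.e. Therefore $F_\omega$ is a Lipschitz map into $\Sigma$ with $[F_\omega] \geq 0$. It agrees with $F_0$ on $\partial(LD)$. By Eq.~(\ref{sphere}) and Corollary~\ref{surgery},
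\begin{equation}
y(\omega) := \big(x(H) - [F_0]\big) + [F_\omega]
\end{equation}
is a tiling.

The points $G(u)$, $H(u)$, $F_0(u)$, and $F_\omega(u)$ are all within $C\eta L$ of $Eu$, wherever they are defined. By the choice of $\eta$, their projections are within $\eps L/4$ of $u$. Likewise, $|Pc(q) - Pq| \leq \eps L/4$ for all $q \in \R^k$. Every cell at which $y(\omega)$ and $x(G)$ differ lies within distance $1$ of one of these four points for some $u \in LD_\eps$. Its tile is thus contained in $\Omega$, and $y(\omega) \in X(\Omega,G)$.

\smallskip
\emph{Step 4: recovering the patch.} Call a cell $Q$ \emph{visible} if $PQ \subseteq LD_{-2\eps}$ and no point of $Q$ has a coordinate in $B_L$. Then $c(Q)$ is a translate of $Q$, and we claim that
\begin{equation}
\label{recover}
Q \in \omega \iff c(Q) \in y(\omega).
\end{equation}
If $Q \in \omega$, then $F_\omega = c \circ h_\omega$ maps $PQ$ onto $c(Q)$, so the coefficient of $c(Q)$ in $[F_\omega]$ is at least $1$. Conversely, let $c(Q) \in y(\omega)$. Its tile is too far inside $LD$ for it to occur in $x(H) - [F_0]$, so $F_\omega(u) \in c(Q)^\circ$ for some $u$. This $u$ is within $\eps L/2$ of $PQ$, whence $F_\omega(u) = c(h_\omega(u))$. By Eq.~(\ref{inj}) we get $h_\omega(u) \in Q^\circ$, so $Q \in \omega$.

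Call $Q$ \emph{deep} if $PQ \subseteq LD_{-3\eps}$ and all coordinates of all points of $Q$ are at distance more than $r+1$ from $B_L$. The cells within distance $r$ of a deep cell $Q$ are visible, and $c$ is a translation on the $(r+1)$-neighborhood of $Q$. So Eq.~(\ref{recover}) gives
\begin{equation}
\varphi(c(Q),y(\omega)_\Omega) = \varphi(Q,\omega) \quad \text{for every deep } Q \in \omega.
\end{equation}
If $Q \in \omega$ is not deep, then its tile lies within $4\eps L$ of $\partial(LD)$, or in one of the sets $\{u \in LD : \dist(E_iu,LB) \leq 2\delta L\}$, each of volume at most $C\eta L^d$. There are thus at most $C\eps L^d$ such cells. The deep cells of $\omega$ have distinct images under $c$, whose tiles fill all but $C\eps L^d$ of the volume of $\Omega$. It follows that
\begin{equation}
|\varphi(y(\omega)_\Omega) - \varphi(\omega)| \leq C\eps L^d.
\end{equation}
Finally, $y(\omega)$ determines the set of deep cells of $\omega$ by Eq.~(\ref{recover}), and this set is nonempty for small $\eps$. By Lemma~\ref{animal}, at most $\exp[C\eps\log(1/\eps)L^d]$ patches give the same tiling $y(\omega)$. Summing over $\omega$ completes the proof.
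\end{proof}

\section{The thermodynamic limit}
\label{sec4}

The pressure is defined by an upper limit, so Proposition~\ref{glue} gives a lower bound only along some sequence of scales. We first extend this bound to all large regions by repeating blocks of one good size. Then we compare periodic tilings with the other two ensembles, and combine the estimates.

\subsection{Lower bounds in general regions}

\begin{lemma}
\label{block}
Given $E \in \Slo$ and $\eps > 0$, there exist $\alpha > 0$ and arbitrarily large $M$ such that
\begin{equation}
\log\Zfix(K,G) \geq (p(E) - \eps)M^d
\end{equation}
for every open cube $K$ of side $M$ and every tight generic grid $G$ with $\|DG - E\| \leq \alpha$ on $K$.
\end{lemma}

\begin{proof}
Fix a generic $G_0 = E + \theta$ with $\theta \in [0,1]^k$, and a small $\gamma > 0$. By Proposition~\ref{glue}, there are arbitrarily large $L$ for which $K_0 := \inte LD_{2\gamma}$ satisfies
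\begin{equation}
\label{goodscale}
\log\Zfix(K_0,G_0) \geq \big(p(E) - C\gamma\log(1/\gamma)\big)L^d.
\end{equation}
Put $M := (1 + 12\gamma)L$ and write $K = w + \inte LD_{6\gamma}$. Choose $z \in \Z^k$ with $|z - G(w)| \leq 1$. By tightness, $|Pz - w| \leq 2\kappa$. The grid $G_1(u) := G_0(u - Pz) + z$ is tight and generic, its dual is the translate of $x(G_0)$ by $z$, and $|G_1 - G| \leq C(1 + \alpha L)$ on $K$.

Let $\xi: \R^d \to [0,1]$ be smooth, equal to $1$ on $w + LD_{4\gamma}$, supported in $w + LD_{5\gamma}$, and with $|\nabla\xi| \leq C/(\gamma L)$. The map $G' := G + \xi(G_1 - G)$ satisfies $\|DG' - E\| \leq C(\alpha + 1/L)/\gamma$ on $K$. It is therefore a tight grid if $\alpha$ is small and $L$ is large in terms of $\gamma$. Make it generic by applying Lemma~\ref{generic} with $\zeta = \xi(1-\xi)$.

Now $x(G') \in X(K,G)$, and $x(G')$ agrees with $x(G_1)$ above $K_0 + Pz$. For $x \in X(K_0,G_0)$, add to $x(G')$ the translate by $z$ of the finite cycle $x - x(G_0)$. By Corollary~\ref{surgery}, this defines an injection $X(K_0,G_0) \to X(K,G)$. It changes the logarithm of each weight by at most $C\gamma L^d$. The lemma follows from Eq.~(\ref{goodscale}) when $\gamma$ is small.
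\end{proof}

\begin{proposition}
\label{lower}
Given $E \in \Slo$ and $\eps > 0$, there exist $\alpha > 0$ and $M$ such that
\begin{equation}
\log\Zfix(\Omega,G) \geq (p(E) - \eps)|\Omega| - C|\partial_M\Omega|
\end{equation}
for every bounded open set $\Omega$ and every tight generic grid $G$ with $\|DG - E\| \leq \alpha$ on $\Omega$. Here $C$ depends only on $P$ and $\varphi$. The bound remains true if one counts only tilings $x$ with $|h_x - h_{x(G)}| \leq CM$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{block} with $\eps/2$ and a large $M$, and apply Eq.~(\ref{super}) to the open cubes of a grid of mesh $M$ that are contained in $\Omega$. The error terms add up to at most $C|\partial_M\Omega| + C|\Omega|/M$. The tilings so obtained have the same height function as $x(G)$ outside these open cubes, which gives the last assertion.
\end{proof}

\begin{corollary}
\label{cont}
The function $p$ is continuous on $\Slo$.
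\end{corollary}

\begin{proof}
Let $E' \in \Slo$ with $\|E' - E\| \leq \alpha$. Apply Proposition~\ref{lower} to a generic $G = E' + \theta$ and to $\Omega = (0,L)^d$. The resulting tilings give distinct patches over $[0,L]^d$, at a distance from $E'$ that is bounded independently of $L$. Hence $p(E') \geq p(E) - \eps$. Upper semicontinuity was noted above.
\end{proof}

\subsection{Periodic tilings}

Let $\Lambda_n$ be period lattices with slopes $E^{(n)} \in \Slo$. We say that they {\bf grow} if the length of the shortest nonzero vector of $P\Lambda_n$ tends to infinity. Let $\Pi_n$ be the open Euclidean Voronoi cell of $P\Lambda_n$ at the origin. For growing lattices, $\Pi_n$ is convex and contains a ball around $0$ whose radius tends to infinity. Therefore, for each fixed $t$, the $t$-neighborhood of $\partial\Pi_n$ has volume $o(|\Pi_n|)$, and the diameter of $\Pi_n$ is at most $C|\Pi_n|$.

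\begin{lemma}
\label{periodic}
If the lattices $\Lambda_n$ grow and $G^{(n)} = E^{(n)} + \theta_n$ is generic, then
\begin{equation}
\log\Zfix(\Pi_n,G^{(n)}) - o(|\Pi_n|) \leq \log\Zper(\Lambda_n) \leq p(E^{(n)})|\Pi_n| + o(|\Pi_n|).
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $n$. Uniformly over $\Lambda$-invariant tilings $x$,
\begin{equation}
\sum_{Q \in x/\Lambda}\varphi(Q,x) = \varphi(x_\Pi) + o(|\Pi|).
\end{equation}
The tiling $x(G)$ is $\Lambda$-invariant. Given $x \in X(\Pi,G)$, add to $x(G)$ all the $\Lambda$-translates of $x - x(G)$. This produces distinct $\Lambda$-invariant tilings. They share the cells whose tiles meet $\partial\Pi$, so one common translation makes $0$ a vertex of all of them. This proves the first inequality.

For the second, classify the tilings counted by $\Zper(\Lambda)$ according to their patch over $\partial\Pi$. This patch is connected because $d \geq 2$. It has $o(|\Pi|)$ cells and lies within distance $C|\Pi|$ of $0$. By Lemma~\ref{animal} there are $e^{o(|\Pi|)}$ classes, so some class $\mathcal{C}$ satisfies
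\begin{equation}
\log\sum_{x \in \mathcal{C}} e^{\varphi(x_\Pi)} \geq \log\Zper(\Lambda) - o(|\Pi|).
\end{equation}
For $x,x' \in \mathcal{C}$, the cycle $x' - x$ is the sum of the $\Lambda$-translates of $x'_\Pi - x_\Pi$. These have disjoint supports, so each of them is a cycle. By Corollary~\ref{surgery}, we may therefore choose an element of $\mathcal{C}$ independently in each translate $\Pi + P\lambda$, $\lambda \in \Lambda$, and obtain a tiling. All these tilings stay within a bounded distance of the slope $E$ of $\Lambda$. Restricting them to $[0,L]^d$ and letting $L \to \infty$ with $n$ fixed gives
\begin{equation}
p(E)|\Pi| \geq \log\sum_{x \in \mathcal{C}} e^{\varphi(x_\Pi)} - C|\partial_{r'}\Pi|,
\end{equation}
and the second inequality follows.
\end{proof}

\subsection{Main theorem}

A {\bf profile} is a $C^1$ map $g: \R^d \to \R^k$ with $Pg = \id$ and $Dg(u) \in \Slo$ for all $u$. We write $g_L(u) := Lg(u/L)$. Every $E \in \Slo$ is a profile.

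\begin{theorem}
\label{main}
Suppose given
\begin{itemize}
\item vectors $v_1,\dots,v_k \in \R^d$, with $k > d \geq 2$, any $d$ of which are linearly independent,
\item a finite range potential $\varphi$,
\item a nondegenerate slope $E$ and a profile $g$, and
\item a nonempty, bounded, connected open set $\Omega \subseteq \R^d$ with $|\partial\Omega| = 0$.
\end{itemize}
Then $p$ is finite and continuous on $\Slo$, and the following hold.
\begin{enumerate}
\item For all growing period lattices $\Lambda_n$ whose slopes tend to $E$,
\begin{equation}
\lim_{n \to \infty} |\Pi_n|^{-1}\log\Zper(\Lambda_n) = p(E).
\end{equation}
\item For every choice of $\theta_L \in [0,1]^k$ with $E + \theta_L$ generic,
\begin{equation}
\lim_{L \to \infty} |L\Omega|^{-1}\log\Zfix(L\Omega,E + \theta_L) = p(E).
\end{equation}
\item With either $\liminf$ or $\limsup$ in place of the inner limit,
\begin{equation}
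\lim_{\delta \downarrow 0}\ \lim_{L \to \infty}\ L^{-d}\log\Zfree(L\overline{\Omega},g_L,\delta L) = \int_\Omega p(Dg(u))\,du.
\end{equation}
\item If $g = E$ outside a compact subset of $\Omega$, then $\int_\Omega p(Dg(u))\,du \leq p(E)|\Omega|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Continuity is Corollary~\ref{cont}. Part (1) follows from it, Lemma~\ref{periodic}, and Proposition~\ref{lower}.

\smallskip
\emph{Part (2).} Write $G := E + \theta_L$. Since $|\partial\Omega| = 0$, every neighborhood of $\partial(L\Omega)$ of fixed width has volume $o(L^d)$. Proposition~\ref{lower} thus gives the lower bound.

For the upper bound, take $T$ with $\overline{\Omega} \subseteq (-T,T)^d$. Let $\Lambda_L$ be generated by points of $\Z^k$ nearest to the $d$ columns of $8TL\,E$. Its slope is $E' = E + O(1/L)$, and its Voronoi cell $\Pi_L$ has volume $O(L^d)$ and contains $[-3TL,3TL]^d$ for large $L$. Choose a generic $G'' = E' + \theta''$ with $\theta'' \in [0,1]^k$. Fix a smooth $\xi: \R^d \to [0,1]$ equal to $1$ on $[-T,T]^d$ and supported in $[-2T,2T]^d$, and put
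\begin{equation}
G'(u) := G''(u) + \xi(u/L)\big(G(u) - G''(u)\big).
\end{equation}
On $[-2TL,2TL]^d$ we have $G - G'' = O(1)$. So $DG' = E + O(1/L)$, and $G'$ is a tight grid. By Lemma~\ref{generic}, we make it generic by an arbitrarily small change on the set where $0 < \xi(u/L) < 1$.

The duals of $G'$ and $G$ agree above $L\Omega$, so $\Zfix(L\Omega,G') = \Zfix(L\Omega,G)$ by Corollary~\ref{surgery}. Also $X(\Pi_L,G') = X(\Pi_L,G'')$. By Lemma~\ref{periodic}, Corollary~\ref{cont}, Eq.~(\ref{super}), and Proposition~\ref{lower},
\begin{align*}
p(E)|\Pi_L| &\geq \log\Zfix(\Pi_L,G') - o(L^d) \\
&\geq \log\Zfix(L\Omega,G) + \log\Zfix(\Pi_L \setminus L\overline{\Omega},G') - o(L^d) \\
&\geq \log\Zfix(L\Omega,G) + p(E)\big(|\Pi_L| - |L\Omega|\big) - o(L^d).
\end{align*}
This is the upper bound.

\smallskip
\emph{Part (3).} Fix a small $\eps > 0$. For each slope $A$ in the compact set $Dg(\overline{\Omega})$, let $\alpha_A$ be given by Proposition~\ref{lower}, and choose $\delta_A > 0$ such that
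\begin{equation}
\label{localupper}
\limsup_{L \to \infty} L^{-d}\log\Zfree([0,L]^d,A,\delta_AL) \leq p(A) + \eps.
\end{equation}
By compactness and continuity, there are disjoint open cubes $K_1,\dots,K_J \subseteq \Omega$ of a common side $\ell$, covering all but $\eps$ of the volume of $\Omega$, and slopes $A^1,\dots,A^J$ such that
\begin{equation}
\|Dg - A^j\| \leq \min\{\alpha_{A^j},\delta_{A^j}/4\} \quad \text{and} \quad |p(Dg) - p(A^j)| \leq \eps \quad \text{on } K_j.
\end{equation}

Choose $\theta \in [0,1]^k$, depending on $L$, with $G := g_L + \theta$ generic. This grid is tight. Applying Proposition~\ref{lower} in each $LK_j$, and then Eq.~(\ref{super}), gives
\begin{equation}
\label{profilelower}
\liminf_{L \to \infty} L^{-d}\log\Zfix(L\Omega,g_L + \theta) \geq \int_\Omega p(Dg) - C\eps.
\end{equation}
The tilings used here stay within a bounded distance of $g_L$ on $L\overline{\Omega}$. Their patches over $L\overline{\Omega}$ are distinct, and passing to these patches changes the weights by a factor $e^{o(L^d)}$. This proves the lower bound.

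For the upper bound, choose $z_j \in \Z^k$ within a bounded distance of the image under $g_L$ of the lowest corner of $LK_j$, and $L' = \ell L - O(1)$, so that the cube $Pz_j + [0,L']^d$ lies in $LK_j$ at distance more than $\kappa$ from its boundary. Let $\delta \leq \min_j \delta_{A^j}\ell/4$, and let $\omega$ be counted by $\Zfree(L\overline{\Omega},g_L,\delta L)$. Take the cells of $\omega$ whose tiles meet $Pz_j + [0,L']^d$ and translate them by $-z_j$. They form a patch $\omega_j$ over $[0,L']^d$, on which
\begin{equation}
|h_{\omega_j} - A^j| \leq \delta L + \delta_{A^j}\ell L/4 + O(1) \leq \delta_{A^j}L'.
\end{equation}
For large $L$, the patch $\omega$ has at most $C\eps L^d$ other cells, and $\varphi(\omega) \leq \sum_j\varphi(\omega_j) + C\eps L^d$. As $\omega$ is connected, Lemma~\ref{animal} shows that at most $\exp[C\eps\log(1/\eps)L^d]$ patches give the same tuple $(\omega_j)$. By Eq.~(\ref{localupper}),
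\begin{equation}
\limsup_{L \to \infty} L^{-d}\log\Zfree(L\overline{\Omega},g_L,\delta L) \leq \int_\Omega p(Dg) + C\eps\log(1/\eps).
\end{equation}

\smallskip
\emph{Part (4).} Choose $\theta$ so that $g_L + \theta$ and $E + \theta$ are both generic. For large $L$ we have $X(L\Omega,g_L + \theta) = X(L\Omega,E + \theta)$. Now compare Eq.~(\ref{profilelower}) with part (2).
\end{proof}

\section{Discussion}
\label{sec5}

\subsection{Relation to earlier results}

For $\varphi = 0$ and $k = d+1$, the function $p$ is, up to sign and parametrization, the surface tension studied in \cite{CKP,Sheffield,Lammers}. In that case more is known, including strict concavity and a large deviation principle for all Lipschitz profiles. Menz and Tassy \cite{MT} obtained a variational principle for homomorphisms into a regular tree by means of a Kirszbraun extension theorem. In the plane, Setiabrata \cite{Setiabrata} has used height functions to prove that the number of reduced pipe dreams has a growth rate.

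The subdivision into blocks in Section~\ref{sec4} follows the pattern common to these variational principles. The new ingredient is Proposition~\ref{glue}. It differs from an extension theorem, and from classical gluing hypotheses such as condition (D) of Ruelle \cite[Section 4.1]{Ruelle}, in that the given patch is not preserved. The patch is cut along a sparse set of de Bruijn surfaces, and the pieces are translated independently of their contents.

\subsection{Consequences and examples}

Theorem~\ref{main} applies to the octagonal, decagonal, and dodecagonal rhombus tilings. It also applies to the icosahedral model, where $v_1,\dots,v_6$ point along the fivefold axes of an icosahedron, with or without matching rule energies. In each case it covers an open set of phason strains containing zero. Since the number of tiles per unit volume tends to $\sum_I|\det E_I|$, the entropy per tile has a limit as well.

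The proof of Proposition~\ref{lower} has a consequence for simulations. Up to an arbitrarily small error, the whole pressure is carried by tilings that arise from a single cut-and-project tiling through rearrangements in disjoint cubes of bounded size. This holds whether or not local moves connect all tilings.

\begin{corollary}
Let $\varphi'$ be another potential, and let $p_t(E)$ be the pressure of $\varphi + t\varphi'$ at $E \in \Slo$. For all but countably many $t$, the expected value of $\varphi'$ per unit volume converges to $\frac{d}{dt}p_t(E)$, both in the periodic ensembles of Theorem~\ref{main}(1) and in the fixed boundary ensembles of Theorem~\ref{main}(2).
\end{corollary}

\begin{proof}
The normalized logarithms of the partition functions are convex in $t$ and converge to $p_t(E)$. Their derivatives therefore converge wherever the limit is differentiable.
\end{proof}

Part (4) of Theorem~\ref{main} says that $-p$ is quasiconvex on $\Slo$ in the sense of Morrey \cite{Morrey}. The usual lamination argument gives the following.

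\begin{corollary}
If $E^+,E^- \in \Slo$ differ by a matrix of rank one, then the segment between them lies in $\Slo$ and $p$ is concave on it.
\end{corollary}

\begin{proof}
Minors are affine along the segment, which proves the first claim. Write $E^+ - E^- = a \otimes n$ and $E = \lambda E^+ + (1-\lambda)E^-$, so that $Pa = 0$. Let $f$ be smooth and periodic with $-\lambda \leq f' \leq 1-\lambda$, where $f'$ takes one of the two extreme values outside a small part of the period. Let $\xi$ be a smooth cutoff with compact support in $\Omega$, equal to $1$ on most of $\Omega$. For large $N$, the map $g(u) = Eu + N^{-1}\xi(u)f(N\,n \cdot u)\,a$ is a profile. Theorem~\ref{main}(4) and the continuity of $p$ give $\lambda p(E^+) + (1-\lambda)p(E^-) \leq p(E)$ in the limit.
\end{proof}

In particular, wherever $p$ is twice differentiable, the phason elastic constants satisfy the Legendre--Hadamard inequalities.

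\subsection{Case: degenerate slopes}

Nondegeneracy cannot be omitted from Theorem~\ref{main}. Take $v_1 = (1,1)$, $v_2 = (1,-1)$, $v_3 = (0,1)$, and $Eu = (u_1/2,u_1/2,u_2)$, so that $\det E_{\{1,2\}} = 0$. A tiling with no cell of type $\{1,2\}$ consists of vertical columns, and is described by a bi-infinite word in the letters $1$ and $2$. The dual of a generic $E + \theta$ corresponds to the alternating word.

Let $\varphi(Q,x)$ be the number of other cells of $x$ that have the same type as $Q$ and share with it an edge parallel to $e_3$. The coefficients of a finite cycle on the cells of any one type add up to zero. Hence a tiling that differs from $x(E+\theta)$ in finitely many cells has no cell of type $\{1,2\}$, and so equals $x(E+\theta)$. Thus $\Zfix = 1$ in every region. On the other hand, the periodic word $\cdots11221122\cdots$ has slope $E$, and it shows that $p(E) \geq 1$.

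Our results therefore do not cover zonotopal boundaries, which force degenerate slopes near the boundary. Nor do they cover free ensembles in which only the numbers of tiles are prescribed and the macroscopic shape is unconstrained. For the latter, a first step would be to answer the following.

\begin{question}
For $\varphi = 0$, does the supremum of $p$ over all slopes equal its supremum over $\Slo$?
\end{question}

\end{document}
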